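\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\mathrm{wt}}

\begin{document}
\title{Classification of Gibbs measures on planar spanning forests}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Kenyon constructed a family $\mu_{s,t}$ of determinantal measures on massless and massive spanning forests of a doubly periodic planar graph, and characterized them as the translation-invariant Gibbs measures of given slope. We show that neither translation invariance nor the existence of a slope has to be assumed. Every Gibbs measure whose bi-infinite paths are parallel, and are not packed at maximal density in any direction, is a mixture of the $\mu_{s,t}$. This covers the slopes with exponential decay of correlations, and it rules out Gibbs measures with a single bi-infinite path. At maximal density uniqueness can fail, even among translation-invariant measures.
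\end{abstract}

\tableofcontents

\section{Introduction}

The uniform spanning tree of $\Z^2$, constructed by Pemantle \cite{Pem}, is not the only random forest that is locally uniform. The dimer model supplies others, in which infinitely many trees run side by side across the plane \cite{BP,Sh2}. Kenyon \cite{K} built such forests from the laplacian and allowed a mass.

Let $\G$ be a connected $\Z^2$-periodic planar graph with periodic conductances $c>0$ and periodic masses $M\ge0$. Theorem 1.3 of \cite{K} attaches to each point $(s,t)$ of a polygon $N$ a determinantal measure $\mu_{s,t}$ on rooted spanning forests. It asserts that $\mu_{s,t}$ is the only translation-invariant Gibbs measure of slope $(s,t)$. We ask which Gibbs measures there are when no invariance and no slope are assumed.

A \emph{trunk} of a forest is a bi-infinite simple path in it. The trunks are \emph{parallel} if they are pairwise disjoint and, among any three, one separates the other two. A forest without trunks qualifies. Fix a face $f_0$. For a face $f$, let $|k(f)|$ be the number of trunks separating $f$ from $f_0$. Let $d(f)$ be the least number of vertices on a curve from $f_0$ to $f$ that meets $\G$ only in vertices. Disjoint trunks use different vertices of such a curve, so $|k|\le d$.

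\begin{theorem}\label{main}
Let $\mu$ be a Gibbs measure on forests of $\G$. Suppose that almost surely the trunks are parallel and
\begin{equation}\label{NF}
\limsup_{f\to\infty}\frac{|k(f)|}{d(f)}<1 .
\end{equation}
Then $\mu$ is a mixture of the measures $\mu_{s,t}$ with $(s,t)$ in the interior of $N$. In particular $\mu$ is translation invariant.
\end{theorem}

Every such mixture satisfies the hypotheses. The following consequences are immediate.

\begin{cor}
\textup{(a)} For $(s,t)$ in the interior of $N$, $\mu_{s,t}$ is the only Gibbs measure, invariant or not, with parallel trunks and $|k(x)|=|sx_2-tx_1|+o(|x|)$ almost surely.

\textup{(b)} No Gibbs measure is supported on forests with a finite, nonzero number of parallel trunks. In particular, none is supported on forests with exactly one or exactly two trunks.
\end{cor}

Part (b) contrasts with strips, where \cite[Theorems 1.1 and 1.2]{K} give a Gibbs measure for each number of bi-infinite trees up to the width. Condition \eqref{NF} cannot be dropped, and the uniqueness in \cite[Theorem 1.3]{K} must be restricted to the interior of $N$:

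\begin{prop}\label{boundary}
Let $\G=\Z^2$, $s,t>0$ and $s+t=1$. There are infinitely many translation-invariant ergodic Gibbs measures of slope $(s,t)$. There are also Gibbs measures of this slope that are not translation invariant.
\end{prop}

We deduce Theorem \ref{main} from a statement about dimers. Here $h$ is the height function, $\Pi$ is the polygon of slopes, and $\nu_\xi$ is the ergodic Gibbs measure of slope $\xi$. Call a measure \emph{frozen along a ray} if there are an outer normal $v\in\Z^2$ to a side of $\Pi$, and a sequence of integers $n$ with $|n|\to\infty$, along which
\[
\tfrac1n\,\E[h(nv)-h(0)]\longrightarrow\max_{\xi\in\Pi}\xi\cdot v .
\]

\begin{theorem}\label{dimers}
Consider the dimer model on a periodic weighted bipartite planar graph for which $\Pi$ has nonempty interior. Every extremal Gibbs measure is either frozen along a ray or equal to $\nu_\xi$ for some $\xi$ in the interior of $\Pi$.
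\end{theorem}

The gaseous slopes are included, and we need them: for $M\not\equiv0$, part (b) of the corollary is a statement about a gaseous phase.

These are analogues of the Aizenman--Higuchi theorem for the Ising model \cite{Aiz,Hig}. For dimers, Sheffield \cite{Sh1} classified the \emph{ergodic} Gibbs measures of interior slope. The closest result without an invariance assumption is Aggarwal's theorem \cite{Agg} on the local statistics of uniform lozenge tilings, a model with no gaseous phase. For periodic weights, local limits have been computed in special families of domains; see for example \cite{BBG}. For forests with $M\equiv0$, Sheffield \cite{Sh2} identified the Gibbs measures without trunks, and Sun \cite{Sun} constructed the $\mu_{s,t}$ from dimers. Rey \cite{Rey} removed the mass by a Doob transform and suggested that this should identify the trunks of $\mu_{s,t}$ with those of a massless model with drift. We carry this out in Section \ref{forests}. From \cite{K} we use the existence of the $\mu_{s,t}$, but not their uniqueness.

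The main step is a bound on the exponential growth of the inverse Kasteleyn matrix in a large disk with nearly planar boundary values (Section \ref{monomers}). Because the spectral curve is a Harnack curve, this bound leaves only finitely many frequencies with which a local probability can vary under translation (Section \ref{rigid}).

\section{Background}

We write $B_R$ for the open disk of radius $R$ about the origin and $J$ for rotation by $+\pi/2$. Edges are drawn as polygonal arcs. Constants $c,C>0$ may change from line to line.

\subsection{Forests and measures}\label{fm}

Add to $\G$ a vertex $\partial$, joined to $v$ by an edge of conductance $M_v$ whenever $M_v>0$. A \emph{forest} is a set of edges whose restriction to $\G$ is a spanning union of trees, where each finite tree has exactly one edge to $\partial$ and each infinite tree has none. The weight $\wt$ of a finite set of edges is the product of their conductances.

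For a finite set $\Lambda$ of vertices, let $E_\Lambda$ be the set of edges with both ends in $\Lambda\cup\{\partial\}$. The \emph{boundary vertices} are $\partial$ and the vertices of $\Lambda$ with a neighbor in $\G\setminus\Lambda$. As in \cite{K,Sh2}, a measure is \emph{Gibbs} if the following holds for every $\Lambda$. Given $F\setminus E_\Lambda$, and given which boundary vertices are connected in $F\cap E_\Lambda$, the law of $F\cap E_\Lambda$ is proportional to weight among the completions with these connections.

Parallel trunks are indexed in order by an interval of $\Z$. They have two \emph{coherent} orientations, in which all the forward ends are consecutive in the cyclic order at infinity. Given one of these, $k$ denotes the function that vanishes at $f_0$ and increases by $1$ on crossing a trunk from right to left.

The measures $\mu_{s,t}$ of \cite{K} are Gibbs and translation invariant. For $(s,t)\ne(0,0)$, having slope $(s,t)$ means that the trunks are parallel and, in one orientation, $k(x)=\rho\cdot x+o(|x|)$ with $\rho=J(s,t)$. The measure $\mu_{0,0}$ has no trunks. It is the usual rooted forest if $M\not\equiv0$. If $M\equiv0$ it is the spanning tree, which is one-ended \cite{BLPS}.

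The polygon $N=-N$ consists of the homology classes of flows on $\G/\Z^2$ with unit vertex capacities. Put $N'=JN$ and $\|x\|=\max_{\rho\in N'}\rho\cdot x$. Linear programming duality (compare the proof of \cite[Lemma 4.1]{K}) gives $d(f)=\|f\|+O(1)$. It also gives, for each side of $N'$, an outer normal $v\in\Z^2$ and a \emph{minimal cut}. This is a simple curve, invariant under translation by $v$, that passes alternately through vertices and faces and has $\|v\|$ vertices per period.

\subsection{Dimers and height functions}

Let $\Gamma$ be a connected $\Z^2$-periodic bipartite planar graph with periodic positive weights and a periodic dimer cover $\omega_0$. The \emph{height function} $h$ of a cover $\omega$ is constant on faces. It changes by $1_{e\in\omega}-1_{e\in\omega_0}$ on crossing an edge $e$ with its white end on the left. The same rule defines height functions on a convex open set $D$, where $\omega$ may be any choice of pieces of edges in $D$ covering each vertex of $D$ once. The weight is then the product over the dimers contained in $D$. The difference of two height functions jumps by $1$ across its \emph{level lines}, the disjoint alternating paths and cycles that form the symmetric difference.

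Let $Z(D,h)$ be the total weight of the covers obtained from $\omega$ by rearranging the dimers contained in $D$. Normalizing gives the dimer measure in $D$ with boundary values $h$. A measure is \emph{Gibbs} if these are its conditional laws. An extremal Gibbs measure is the limit of its conditional laws in large disks, for almost every boundary condition. For dimer measures in $D$, and hence for extremal Gibbs measures,
\begin{equation}\label{var}
\operatorname{Var}\big(h(x)-h(y)\big)\le C(1+|x-y|).
\end{equation}
Indeed, two independent samples differ by cycles with independent fair orientations, and at most $C(1+|x-y|)$ of these separate $x$ from $y$.

Let $\Pi$ be the convex hull of the slopes of periodic covers, and assume that it has nonempty interior. A function is \emph{$\Pi$-Lipschitz} if it is Lipschitz with gradient in $\Pi$ almost everywhere. Every such function is within bounded distance of a height function, and conversely \cite{CKP,Sh1}.

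We may assume that some periodic function $p>0$ on the edges sums to $1$ at every vertex. To see this, contract the dimers of $\omega_0$ and direct the other edges from black to white. The quotient has directed cycles with independent homology classes, and every nontrivial cycle on the torus meets one of them. So exactly one strongly connected component lifts to an infinite set. Any cover differs from $\omega_0$ by directed cycles and bi-infinite directed paths, and the paths begin and end in this component. Hence no cover uses an edge between two components. Delete these edges and the resulting finite pieces, which are independent of the rest under any Gibbs measure. Every remaining edge lies in a periodic cover, and we take for $p$ an average of such covers.

Let $K(w,b)$ be a periodic Kasteleyn matrix, and let $A(b,w)$ be the inverse of its restriction to the finite graph defining $Z=Z(D,h)$. The probability of a set of edges $w_ib_i$ is $\det(A(b_i,w_j))$ times the product of their signed weights \cite{K97}. By Cramer's rule,
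\begin{equation}\label{cramer}
|A(b,w)|\le Z(b,w)/Z,
\end{equation}
where $Z(b,w)$ is the total weight of the matchings of this graph that leave exactly $b$ and $w$ uncovered.

\subsection{Surface tension and the spectral curve}

\begin{theorem}[{\cite[Chapter 9]{Sh1}}]\label{sheff}
For $\xi$ in the interior of $\Pi$ there is a unique ergodic Gibbs measure $\nu_\xi$ of slope $\xi$, and it is extremal.
\end{theorem}

For $z\in(\C^*)^2$ let $P(z)=\det K(z)$, where $K(z)$ is the action of $K$ on functions with $u(b+x)=z^xu(b)$. Let $\sigma:\Pi\to\R$ be the surface tension. For $\xi$ in the interior of $\Pi$, define a compact convex set and its support function by
\[
\cC=\{X\in\R^2: JX\in\partial\sigma(\xi)\},\qquad
H(x)=\max_{X\in\cC}X\cdot x=\lim_{\alpha\downarrow0}\frac{\sigma(\xi+\alpha Jx)-\sigma(\xi)}{\alpha}.
\]
The rotation $J$ appears because the slope of a periodic cover is $J$ times the homology class of the white-to-black flow $\omega-\omega_0$. The next theorem follows from the facts that $\sigma$ is dual to the Ronkin function of $P$ and that $\{P=0\}$ is a Harnack curve.

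\begin{theorem}[\cite{KOS}]\label{kos}
The convex function $\sigma$ is strictly convex in the interior of $\Pi$. It is smooth there with positive definite Hessian, except at finitely many points. For $X\in\cC$, $P$ has at most two zeros on the torus $\{|z_i|=e^{X_i}\}$. If $\cC$ is not a single point, all these zeros are real.
\end{theorem}

We use the variational principle in the following form; see \cite{CKP} for dominoes and \cite[Chapter 7]{Sh1}, \cite{KOS,Kuch} for periodic graphs. Put $I_D(g)=\int_D\sigma(\nabla g)$. The \emph{rescaling} of a function $h$ on $nD$ is $h(n\,\cdot)/n$.

\begin{theorem}\label{vp}
Let $D$ be a disk or a rectangle.
\begin{enumerate}
\item[\textup{(a)}] Let $\mathcal A$ be a compact set of $\Pi$-Lipschitz functions on $D$. The height functions on $nD$ whose rescalings are within $o(1)$ of $\mathcal A$ have total weight at most $\exp(-n^2\inf_{\mathcal A}I_D+o(n^2))$.
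\item[\textup{(b)}] If $\xi$ is interior and $h_n(x)=\xi\cdot x+o(n)$ on $\partial(nD)$, then $\log Z(nD,h_n)=-n^2|D|\sigma(\xi)+o(n^2)$.
\item[\textup{(c)}] If the rescaled boundary values converge, the rescaled random height function converges in probability to the minimizer of $I_D$ among $\Pi$-Lipschitz functions with the limiting boundary values.
\end{enumerate}
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.3]{DS}}]\label{dss}
Suppose that a minimizer $g$ of $I_D$ is not differentiable at $0\in D$. Then some side of $\Pi$, with outer normal $v$, satisfies $g(tv)-g(0)=t\max_{\xi\in\Pi}\xi\cdot v$ for all small $t>0$ or for all small $t<0$.
\end{theorem}

\section{Monomers}\label{monomers}

In this section $\xi$ is a fixed interior point of $\Pi$.

\subsection{Short augmenting paths}

Given a matching $\omega$, direct its dimers from white to black and the other edges from black to white. A simple directed path from an uncovered black vertex to an uncovered white vertex is \emph{augmenting}: exchanging its dimers and non-dimers covers both endpoints.

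\begin{lemma}\label{repair}
There are $c_*,C>0$ such that the following holds for large $R$. Let $\omega$ cover every vertex in a closed disk of radius $R$ except a black $b$ and a white $w$, both within $c_*R$ of the center. Suppose that $h(x)-\xi\cdot x$ has oscillation at most $c_*R$ on the boundary circle. Then the disk contains an augmenting path from $b$ to $w$ of length at most $CR$.
\end{lemma}

\begin{proof}
Take the center to be the origin. The function $h$ is single-valued on the annulus $2c_*R\le|x|\le R$. Normalize it so that $|h-\xi\cdot x|\le c_*R$ on the outer circle. On the inner circle $h-\xi\cdot x$ has oscillation at most $Cc_*R$, so it is everywhere at most $Cc_*R$ or everywhere at least $-Cc_*R$. We treat the first case; the second is symmetric.

Let $\eta=\operatorname{dist}(\xi,\partial\Pi)$, and let $g$ be a height function within bounded distance of $\xi\cdot x+\eta(R/2-|x|)$. If $c_*$ is small, $g-h$ is at least $\eta R/4$ on the inner circle and negative on the outer one. So at least $\eta R/5$ disjoint level lines surround the inner circle. They are directed cycles, and one of them has length at most $CR$.

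Let $S_j$ be the set of black vertices reachable from $b$ in at most $2j$ steps, and let $W_j$ be the set of its neighbors. Until $w$ or the cycle is reached, we have $|S_{j+1}|=|W_j|+1$. Also $|W_j|-|S_j|$ is the sum of $p$ over the edges leaving $S_j\cup W_j$, which is at least $c|S_j|^{1/2}$ by isoperimetry. Hence $|S_j|\ge cj^2$, and $w$ or the cycle is reached within $CR$ steps. In the same way $w$ is reached within $CR$ steps from $b$ or from the cycle. Concatenate and erase loops.
\end{proof}

Augmenting along this path changes the weight by a factor $e^{O(R)}$, and each resulting matching has at most $e^{O(R)}$ preimages. We call this a \emph{repair at scale $R$}.

\subsection{Growth of the inverse Kasteleyn matrix}

Let $n\to\infty$ along some sequence, and let $h_n$ be height functions with
\begin{equation}\label{flat}
h_n(x)=\xi\cdot x+o(n)\quad\text{on }\partial B_n .
\end{equation}
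Write $\nu_n$, $Z_n$, $Z_n(b,w)$ and $A_n$ for the objects attached to $(B_n,h_n)$. By Theorem \ref{vp}(a),(b) and strict convexity,
\begin{equation}\label{ld}
\nu_n\Big(\sup_{B_n}|h-\xi\cdot x|>\eps n\Big)\le e^{-c(\eps)n^2}\quad\text{for large }n.
\end{equation}

\begin{prop}\label{growth}
There is $c_0>0$ such that $|A_n(b,w)|\le e^{H(b-w)+o(n)}$ uniformly over $b,w\in B_{c_0n}$.
\end{prop}

\begin{proof}
Take $c_0$ small compared with $c_*$. By \eqref{cramer} it suffices to bound $Z_n(b,w)/Z_n$ along a subsequence on which $b/n\to x_b$ and $w/n\to x_w$. A matching $\omega$ counted by $Z_n(b,w)$ has a height function $h$ which equals $h_n$ outside $B_n$ and has an extra unit jump across a half circle with diameter $[b,w]$. Call $\omega$ \emph{good} if $|h-\xi\cdot x|\le\eps n$ on $B_n$.

A repair at scale $n$ changes $h$ by the winding number of the closed curve formed by the augmenting path and the half circle. This curve has length $O(n)$. Its winding number is coarsely Lipschitz, so a value $m$ forces order $m$ level sets with perimeter of order $m$. Thus the winding number is $O(\sqrt n)$. By \eqref{ld}, the matchings that are not good have total weight at most $Z_ne^{Cn-c(\eps/2)n^2}$, which is negligible. Let $Z'$ be the total weight of the good ones.

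If $x_b=x_w$, a repair at scale $\delta n$ with $\eps\ll\delta$ gives $Z'\le e^{C\delta n}Z_n$. Since $\delta$ is arbitrary, we are done in this case.

Now let $x_b\neq x_w$, and choose parameters $\eps\ll\delta\ll\alpha\ll1$. Let $D$ be the rectangle of width $\delta$ whose axis is the segment $[x_b,x_w]$ shortened by $\delta$ at each end. For large $n$, $nD$ misses the half circle. Left and right refer to travel from $b$ to $w$, and $e$ is the unit normal pointing left. Fix a large constant $C_1$. Let $Y_j$ be the total weight of the height functions $g$ on $nD$ with
\[
|g-\xi\cdot x|\le C_1\ \text{ on the right side},\qquad |g-\xi\cdot x+j|\le C_1\ \text{ on the left side},
\]
and no condition on the short sides. We claim that
\begin{equation}\label{swap}
Z'\,Y_j\le e^{C\delta n}\,Z_n\,Y_{j-1}\qquad\text{for }j>3\eps n .
\end{equation}

Take a good $\omega$ and a function $g$ counted by $Y_j$. Then $h-g$ is at most $\eps n+C_1$ on the right side and at least $2\eps n-C_1$ on the left side. So it has a level line $\lambda$ that joins the short sides, avoids the long sides, and has the larger values on its left. By our sign convention, $\lambda$ is directed for $\omega$ from the end near $b$ to the end near $w$.

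Exchange the two configurations along $\lambda$. This raises $g$ by $1$ on the left of $\lambda$ and produces a function counted by $Y_{j-1}$. For $\omega$ we make the exchange only on the longest subpath of $\lambda$ that is made of whole edges and begins and ends with dimers of $\omega$. The new matching has two more uncovered vertices: a white one within $3\delta n$ of $b$, and a black one within $3\delta n$ of $w$. The product of the two weights has changed by a bounded factor, and the exchange can be undone once the ends of $\lambda$ are known.

Consider the disjoint disks of radius $3\delta n/c_*$ about $b$ and $w$. Each boundary circle crosses the half circle once and crosses $nD$ in a single arc, so the new heights on it differ from $h$ by $O(1)$. Two repairs at this scale now give a cover counted by $Z_n$. This proves \eqref{swap}.

Put $j_0=\lceil3\eps n\rceil$ and $j_1=\lfloor\alpha\delta n\rfloor$. Theorem \ref{vp}(b) gives
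\[
\log Y_{j_1}\ge-n^2|D|\,\sigma(\xi-\alpha e)-o(n^2).
\]
A rescaled limit $g$ of functions counted by $Y_{j_0}$ differs from $\xi\cdot x$ by $O(\eps)$ on the long sides and by $O(\delta)$ on the short sides. So $\int_D(\nabla g-\xi)=O(\eps+\delta^2)$. Bounding $\sigma$ below by a supporting plane at $\xi$, Theorem \ref{vp}(a) gives
\[
\log Y_{j_0}\le-n^2|D|\,\sigma(\xi)+C(\eps+\delta^2)n^2+o(n^2).
\]
Multiply \eqref{swap} over $j_0<j\le j_1$ to get
\[
\limsup\frac1n\log\frac{Z'}{Z_n}\le C\delta+\frac{|D|\big(\sigma(\xi-\alpha e)-\sigma(\xi)\big)+C(\eps+\delta^2)}{\alpha\delta-3\eps}.
\]
Let $\eps\to0$, then $\delta\to0$, then $\alpha\to0$. Since $-|x_w-x_b|\,e=J(x_b-x_w)$, the right side tends to $H(x_b-x_w)$.
\end{proof}

\section{Gibbs measures for dimers}\label{rigid}

\subsection{Translates of a local event}

The argument of this subsection is modeled on Gelfand's theorem that an element of a Banach algebra with bounded positive and negative powers and spectrum $\{1\}$ is the identity.

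Let $T$ be the shift on functions on $\Z$. For a finite subset $\Theta$ of the unit circle, put $q_\Theta(t)=\prod_{\theta\in\Theta}(t-\theta)$. A sequence of functions $a_n(m)$ is \emph{$\Theta$-tame} if there is $c_1>0$ with the following property: for every $\delta>0$ there is $c_2>0$ such that
\[
|q_\Theta(T)^ja_n(m)|\le\delta^je^{o(n)}\quad\text{uniformly over }|m|\le c_1n,\ 0\le j\le c_2n .
\]

\begin{lemma}\label{tame}
Assume \eqref{flat}, and let $e$ be a basis vector of $\Z^2$. There is a finite set $\Theta$ such that $a_n(m)=A_n(b+me,w+me)$ is $\Theta$-tame for all fixed $b$ and $w$.
\end{lemma}

\begin{proof}
Consider Laurent polynomials in $z,z'\in(\C^*)^2$, and put $t=z^e/z'^e$. On polynomials of degree at most $c_0n/4$, define a linear functional by
\[
\Phi_n(z^xz'^{-y})=A_n(b+x,w+y).
\]
Applying the adjugate of $K(z)$ to the identity $KA_n=I$ shows that $\Phi_n(P(z)z^xz'^{-y})$ depends only on $x-y$. So $\Phi_n$ vanishes on the multiples of $(t-1)P(z)$ in its domain. From $A_nK=I$ we get the same for $(t-1)P(z')$.

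Complete the Laurent polynomials in the weighted $\ell^1$ norm with $\|z^xz'^{-y}\|=e^{H(x-y)}$. Since $H$ is subadditive, the result is a commutative Banach algebra. Proposition \ref{growth} says that $|\Phi_n(g)|\le e^{o(n)}\|g\|$. The characters of the algebra are the evaluations at points with $|z_i|=|z_i'|=e^{X_i}$ for some $X\in\cC$.

Let $\mathcal I$ be the ideal generated by $(t-1)P(z)$ and $(t-1)P(z')$. At a character that vanishes on $\mathcal I$, either $t=1$, or $z$ and $z'$ are zeros of $P$ on the same torus over $\cC$. By Theorem \ref{kos}, $t$ then lies in a fixed finite subset $\Theta$ of the unit circle. So $q=q_\Theta(t)$ has spectral radius zero modulo the closure of $\mathcal I$.

Given $\delta$, there are therefore an integer $r\ge1$ and a Laurent polynomial $g$ with $\|g\|<\delta^r$ such that $q^r-g$ is a polynomial combination of the two generators. Then $q^{ri}-g^i$ is such a combination, of degree $O(i)$. Also $\|t^m\|=1$. For $|m|\le c_0n/16$ and $i$ at most a small multiple of $n$, we get
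\[
|q_\Theta(T)^{ri}a_n(m)|=|\Phi_n(t^mg^i)|\le\delta^{ri}e^{o(n)} .
\]
Exponents not divisible by $r$ cost only a constant factor.
\end{proof}

\begin{lemma}\label{bounded}
\textup{(a)} If $a_n$ is $\Theta$-tame and $a_n'$ is $\Theta'$-tame, then $a_na_n'$ is $\Theta\Theta'$-tame.

\textup{(b)} If $a_n$ is $\Theta$-tame, $|a_n|\le1$ on $\Z$, and $a_n\to a$ pointwise, then $q_\Theta(T)a=0$.
\end{lemma}

\begin{proof}
(a) The polynomial $q_{\Theta\Theta'}(tt')$ vanishes on $\Theta\times\Theta'$, so it equals $u\,q_\Theta(t)+u'q_{\Theta'}(t')$ for fixed polynomials $u,u'$. Apply its $j$th power to $a_n(m)a_n'(m')$, expand, and set $m=m'$. The result is at most $(C\delta)^je^{o(n)}$.

(b) Let $s(t)$ be the Laurent polynomial equal to $c|q_\Theta(t)|^2$ on the circle, with $c$ chosen so that $0\le s\le1$ there. Let $\psi$ be smooth on $[0,1]$ and zero on $[0,\eta]$ for some $\eta>0$. The Bernstein polynomials
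\[
\psi_j(s)=\sum_{i\ge\eta j}\psi(i/j)\binom ji s^i(1-s)^{j-i}
\]
converge to $\psi$ in $C^1$. Hence the Fourier coefficients of $\psi_j\circ s$ converge in $\ell^1$ to those of $\psi\circ s$.

On the other hand, $\psi_j\circ s$ is $q_\Theta^{\lceil\eta j\rceil}$ times a Laurent polynomial of degree $O(j)$ and $\ell^1$ norm at most $C^j$. Choose $\delta$ with $C\delta^\eta<1/2$, and let $j$ be a small multiple of $n$. Tameness gives $\psi_j(s(T))a_n(m)\to0$ for each $m$. Since $|a_n|\le1$, it follows that $\psi(s(T))a=0$.

So the Fourier transform of $a$ is a distribution supported on $\Theta$, and $a(m)=\sum_{\theta\in\Theta}P_\theta(m)\theta^m$ with polynomials $P_\theta$. As $a$ is bounded, these polynomials are constant.
\end{proof}

\subsection{Proof of Theorem \ref{dimers}}

Let $\nu$ be an extremal Gibbs measure. Normalize $h(0)=0$ and put $\bar h=\E h$. Along a subsequence, the rescalings of $\bar h$ converge locally uniformly to a $\Pi$-Lipschitz function $g$. By \eqref{var}, the rescalings of $h$ converge to $g$ in probability. By Theorem \ref{vp}(c), $g$ minimizes $I_D$ in the unit disk.

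Suppose that $g$ is not differentiable at $0$, or that $\nabla g(0)\in\partial\Pi$. Using Theorem \ref{dss} in the first case, we find an outer normal $v$ such that $g(tv)/t\to\max_{\Pi}\xi\cdot v$ as $t\to0$ from one side. A diagonal sequence then shows that $\nu$ is frozen along a ray.

Otherwise $\xi=\nabla g(0)$ is interior. A diagonal sequence gives radii $n\to\infty$ along which $\sup_{B_n}|h-\xi\cdot x|=o(n)$ in probability, and, after passing to a subsequence, almost surely. So there are boundary values satisfying \eqref{flat} for which $\nu_n\to\nu$.

Let $S$ be a finite set of edges. The probability $\nu_n(S+me)$ is a fixed polynomial in sequences of the kind in Lemma \ref{tame}. By Lemma \ref{bounded}, $m\mapsto\nu(S+me)$ is annihilated by $q_\Theta(T)$, with $\Theta$ depending only on $|S|$. Using both basis vectors and all translates of $S$, we see that
\[
x\longmapsto\nu(S+x)\quad\text{is a finite linear combination of unitary characters of }\Z^2 .
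\]
In particular, the averages of the translates $\nu^x$ over large squares converge to a translation-invariant Gibbs measure $\bar\nu$.

The two discrete partial derivatives of $\bar h$ are also finite combinations of characters. Their components at a nontrivial character form a closed form, which is the gradient of a multiple of that character. So $\bar h$ is linear up to a bounded error, and its slope must be $\xi$. By \eqref{var},
\[
\E\,|h(x+y)-h(x)-\xi\cdot y|^2\le C(1+|y|)
\]
uniformly in $x$. Hence every ergodic component of $\bar\nu$ has slope $\xi$, and $\bar\nu=\nu_\xi$ by Theorem \ref{sheff}.

Finally, let $\chi$ be a nontrivial character and let $|\zeta|\le1$. The averages of $(1\pm\operatorname{Re}(\zeta\chi(x)))\nu^x$ converge to two Gibbs probability measures whose mean is $\nu_\xi$. Since $\nu_\xi$ is extremal, they coincide. Thus no nontrivial character occurs in $\nu(S+x)$, and $\nu=\bar\nu=\nu_\xi$. \hfill$\square$

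\section{From forests to dimers}\label{forests}

\subsection{Moves}

Take a forest with parallel, coherently oriented trunks, and let $\gamma$ denote their union. Every tree has at most two ends. Give each vertex an \emph{arrow}: a trunk vertex points forward, and any other vertex points toward $\partial$, toward its trunk, or toward the unique end of its tree. The \emph{past} of $u\notin\gamma$ is the set of vertices whose forward path contains $u$. It is finite.

A \emph{move} changes finitely many arrows, creates no cycle, and leaves the backward end of each trunk connected to its forward end. Moves preserve parallelism and \eqref{NF}. A measure is \emph{move-invariant} if replacing one pattern of arrows on a finite set by another, wherever this is a move, has Radon--Nikodym derivative equal to the ratio of the weights.

\begin{lemma}\label{moves}
A Gibbs measure with parallel trunks, oriented by a fair coin or by a rule invariant under moves, is move-invariant.
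\end{lemma}

\begin{proof}
Let $F'$ be obtained from $F$ by a move. On each rerouted trunk choose a finite segment containing all the changes, with the same endpoints in $F$ and $F'$. Consider the vertices whose forward path, in $F$ or $F'$, meets a changed arrow or one of these segments before any other trunk vertex. There are finitely many. Let $\Lambda$ contain them and all their neighbors.

A path in $F\cap E_\Lambda$ between boundary vertices then consists of unchanged edges and whole segments, and the same holds for $F'$. So $F$ and $F'$ induce the same connections. Partition according to the first suitable $\Lambda$ in an exhaustion, and apply the Gibbs property.
\end{proof}

\subsection{Removing the mass}

Let $L=\Delta+M$, where $\Delta$ is the laplacian. Let $U$ be a set of vertices, nonempty if $M\equiv0$. Let $P_U$ be the law of the arrows off $U$ given by Wilson's algorithm \cite{Wil,BLPS}, for the walk stopped on $U\cup\{\partial\}$. Let $G_U$ be the Green function of $L$ with Dirichlet conditions on $U$. For a finite set $S$, write $a$ for the arrows in $S\setminus U$ and $\eta$ for the remaining arrows. Then
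\begin{equation}\label{wilson}
P_U(a,d\eta)=\wt(a)\,\det\big(G_U|_{S\setminus U}\big)\,1\{a\cup\eta\text{ has no cycle}\}\,P_{U\cup S}(d\eta).
\end{equation}
In a finite wired domain, this is the matrix-tree theorem combined with Jacobi's formula for minors of an inverse. It passes to the limit, because the stopped walks from the neighbors of $S$ are unlikely to travel far and then return to $S$. The same formula holds for a transient walk with directed conductances, with Wilson's algorithm rooted at $U\cup\{\infty\}$.

\begin{lemma}\label{trunklaw}
Assume that $M\not\equiv0$, or that $\gamma\ne\emptyset$ almost surely. A measure is move-invariant if and only if it has the form $\pi(d\gamma)P_\gamma$, where $\pi$ satisfies
\begin{equation}\label{ratio}
\frac{d\pi(\gamma')}{d\pi(\gamma)}=\frac{\wt(\gamma')}{\wt(\gamma)}\cdot\frac{\det(G_\gamma|_{S\setminus\gamma})}{\det(G_{\gamma'}|_{S\setminus\gamma'})}
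\end{equation}
whenever $\gamma'$ is obtained by rerouting $\gamma$ inside a finite set $S$.
\end{lemma}

\begin{proof}
Suppose that the measure is move-invariant. Condition on $\gamma$ and on the arrows outside a finite set $S$. The remaining arrows are then produced by Wilson's algorithm for a walk that is random in $S$ and follows the given arrows elsewhere. The unconstrained walks from a fixed finite set stop after finitely many steps. So the constraint is unlikely to affect them when $S$ is large, and the conditional law given $\gamma$ is $P_\gamma$.

Now compare \eqref{wilson} for $\gamma$ and $\gamma'$, noting that $\gamma\cup S=\gamma'\cup S$. This shows that \eqref{ratio} implies move-invariance. For the converse, the right side of \eqref{ratio} does not change when $S$ is enlarged, by Jacobi's formula. So we may take $S$ connected, and use patterns $a,a'$ that lead inside $S$ to $\gamma,\gamma'$ respectively.
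\end{proof}

Suppose that $M\not\equiv0$. Following \cite{Rey}, we take a Doob transform. Twist the transition matrix of the killed walk on $\G/\Z^2$ by $e^{tx_1}$. Its Perron root is log-convex in $t$, is less than $1$ at $t=0$, and tends to infinity. So it equals $1$ at some $t>0$, where its derivative is positive. This gives a function $\phi>0$ with $L\phi=0$ and $\phi(v+x)=e^{tx_1}\phi(v)$.

The directed conductances $\tilde c_{vu}=c_{vu}\phi(u)/\phi(v)$ are periodic. They define a walk with no killing and with nonzero drift. Write $\tilde P_U$ for the corresponding Wilson measure.

\begin{lemma}\label{drift}
For every $U$, $\tilde P_U$-almost surely, every vertex outside $U$ has a finite past, and at most one tree is not attached to $U$.
\end{lemma}

\begin{proof}
Rescale by $n$ along the drift and by $\sqrt n$ across it. The traces of two independent walks converge to the graphs of two independent nondegenerate Brownian motions, which cross almost surely. By planarity, one walk almost surely hits the loop erasure of the other. This proves the second assertion.

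In particular $\tilde P_\emptyset$ gives a translation-invariant tree, which has at most two ends \cite{BK,BLPS}. If it had a trunk, all trunk vertices in $B_n$ would lie on the forward path of one of them. By a large deviation bound for the walk, with probability tending to $1$ no forward path from $B_n$ has more than $Cn$ vertices in $B_n$. So the trunk would have density zero, contradicting invariance. Hence pasts are finite under $\tilde P_\emptyset$.

Next, the tree attached to $u$ is finite under $\tilde P_{\{u\}}$. Otherwise, redirect arrows along a finite path from $u$ to the tree that is not attached to $u$. By \eqref{wilson}, this would give an infinite past with positive $\tilde P_\emptyset$-probability.

For general $U$ we use a domination argument as in \cite{LMS}. Given the forward path $\beta$ of $u$, the past of $u$ is the tree attached to $u$ under $\tilde P_{U\cup\beta}$. Couple this measure with $\tilde P_{\{u\}}$ by popping cycles from the same stacks. A path that already leads to $u$ is never popped, so this tree is contained in the tree attached to $u$ under $\tilde P_{\{u\}}$.
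\end{proof}

Passing from $c$ to $\tilde c$ conjugates $G_U$ by $\phi$, and it does not change the ratio $\wt(\gamma')/\wt(\gamma)$. So \eqref{ratio} is unchanged. Therefore, if $\pi(d\gamma)P_\gamma$ is move-invariant for $(c,M)$, then $\pi(d\gamma)\tilde P_\gamma$ is move-invariant for $\tilde c$. It has the same trunks and no edges to $\partial$. When $M\equiv0$ we put $\tilde c=c$ and $\tilde P=P$.

\subsection{Temperley's bijection}

A tree without a trunk will be called \emph{stray}. An oriented forest with parallel trunks is \emph{admissible} if it has no edges to $\partial$, it has at most one stray tree, and the end of this tree does not lie between the forward ends of two consecutive trunks. If the last condition fails, it holds after all trunks are reversed.

The duals of the edges outside an admissible forest form a forest with no finite components. Distinct dual trees are separated by a trunk, so each component of $\R^2\setminus\gamma$ contains exactly one dual tree. In the cyclic order at infinity there is a dual end between any two primal ends, and conversely. Indeed, the region between two disjoint rays of one forest contains, by K\H{o}nig's lemma, a ray of the other.

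Thus, when there are trunks, each dual tree has exactly one end next to the forward end of a trunk. When there are none, the dual tree has only one end. Call these ends \emph{exits}, and direct each dual tree toward its exit.

Let $\Gamma$ have the vertices and faces of $\G$ as its black vertices and the edges of $\G$ as its white vertices, joined according to incidence. Give the edge joining $v$ to $vu$ weight $\tilde c_{vu}$, and give the edges at faces weight $1$. Matching each black vertex with its arrow gives a dimer cover $\tau(F)$, as in \cite{KPW}.

\begin{lemma}\label{temperley}
For admissible $F$, $\tau$ is a bijection from the forests obtained from $F$ by a move to the covers that differ from $\tau(F)$ in finitely many dimers. It preserves ratios of weights.
\end{lemma}

\begin{proof}
A move changes finitely many dual edges and does not change the exits. After these edges are deleted, each remaining dual piece drains to an exit or to a deleted edge. So the dual arrows change only along finitely many finite paths.

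Conversely, change finitely many dimers of $\tau(F)$. The new primal and dual arrows do not cross. They contain no cycle, since by Euler's formula a cycle would enclose an odd number of vertices of $\Gamma$. Every forward path eventually follows old arrows. So the backward end $a_i$ of the $i$th trunk now leads to some forward end $b_j$ or to the stray end, and every dual path leads to an exit.

By admissibility, the ends $a_i$ and the stray end lie in one arc of the cyclic order. Between any two of them this arc contains a dual end but no exit. A primal path joining two of them would cut this dual end off from all exits. Hence $a_i$ leads to some $b_{j(i)}$, and $i\mapsto j(i)$ is injective. This map is increasing by planarity and fixes all but finitely many $i$, so it is the identity.

So the primal arrows have undergone a move. The dual arrows still lead to the exits, so the new cover is the image under $\tau$ of the new forest.
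\end{proof}

Thus $\tau$ identifies move-invariant measures on admissible forests with dimer Gibbs measures supported on its image.

\subsection{Heights and trunks}

We normalize heights by angles, as in \cite{KPW}. The faces of $\Gamma$ are the corners of $\G$. For an edge of $\Gamma$, let $\alpha,\alpha'$ be the angles of the two adjacent corners. Put
\[
2\pi p_0(v,e)=\tfrac12(\alpha+\alpha'),\qquad 2\pi p_0(f,e)=\pi-\tfrac12(\alpha+\alpha')+\mathrm{turn}(e),
\]
where $\mathrm{turn}(e)$ is the total turning along $e$, traversed with $f$ on the left. Then $p_0$ sums to $1$ at each vertex of $\Gamma$. We use it in place of $\omega_0$, which only translates $\Pi$. Now $2\pi h$ can be taken to be a lift to $\R$ of the direction bisecting each corner.

The next lemma is a planar version of the relation between height change and homology on the torus \cite{DG,Sun}.

\begin{lemma}\label{winding}
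Let $F$ be admissible with no stray tree, and let $k(x)=\rho\cdot x+o(|x|)$ with $\rho\ne0$. Then the height function of $\tau(F)$ is $-\rho\cdot x+o(|x|)$.
\end{lemma}

\begin{proof}
At a corner of a vertex $v$, subtract from $2\pi h$ the counterclockwise angle from the arrow of $v$ to the bisector. The result $\theta(v)$ does not depend on the corner, and it lifts the direction of the arrow. No dimer is crossed when one follows a forward path along its left side, so $\theta$ changes along the path by its turning.

On each tree $k$ is constant up to $1$. So all forward paths have the same asymptotic direction, perpendicular to $\rho$. Let $\Psi(v)$ be the limit of $\arg(z-v)$ as $z$ runs along the forward path of $v$, starting from the value $\theta(v)$. Secant directions of a simple path have a continuous lift, so $\Psi$ is constant along forward paths, and hence on each tree. The forward path of $v$ meets the ray from $v$ in direction $\rho$ only within distance $o(|v|)$ of $v$, and therefore only $o(|v|)$ times. So
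\[
2\pi h(v)=\Psi(v)+o(|v|).
\]

It remains to compare consecutive trees. Let $e=vu$ join a tree to the next one on its left, so that the dual arrow across $e$ points forward. Give $e$ at $v$ the direction $\theta(v)$ plus the counterclockwise angle from the arrow of $v$ to $e$. Let $\Psi'$ be the limiting secant direction of the path consisting of $e$ followed by the forward path of $u$. The region counterclockwise from the forward path of $v$ to this path lies, far out, between two consecutive forward ends. So $\Psi'=\Psi(v)$.

Now follow $e$ along its right side, where no dimer is crossed. Let $\beta\in(0,2\pi)$ be the counterclockwise angle at $u$ from its arrow to $e$. If $e$ arrives at $u$ in lifted direction $\theta'$, the definition of $p_0$ gives $\theta(u)=\theta'-\pi-\beta$. Continuous turning would give $\theta'+\pi-\beta$. Hence $\Psi(u)=\Psi'-2\pi=\Psi(v)-2\pi$, and so $\Psi=-2\pi k+O(1)$.
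\end{proof}

\begin{lemma}\label{identify}
We have $\Pi=N'$. For nonzero $\rho=J(s,t)$ in the interior of $N'$, the oriented trunks of $\mu_{s,t}$ have the same law as the bi-infinite primal paths of $\nu_{-\rho}$. Along any whole number of periods of a minimal cut, every cover satisfies
\begin{equation}\label{cut}
h(\mathrm{end})-h(\mathrm{start})=\tfrac12\big(\#\mathrm{left}-\#\mathrm{right}\big),
\end{equation}
where we count the vertices and faces on the cut according to the side to which their arrows point.
\end{lemma}

\begin{proof}
Orient the trunks of $\mu_{s,t}$ so that $k(x)=\rho\cdot x+o(|x|)$, and resample the other arrows from $\tilde P_\gamma$. A stray tree would be unique and would lie between two consecutive trunks. It would then have density zero, so by translation invariance there is none. By Lemmas \ref{temperley} and \ref{winding}, the image under $\tau$ is an invariant Gibbs measure of almost sure slope $-\rho$. Hence $\Pi\supset N'$, and the image is $\nu_{-\rho}$ by Theorem \ref{sheff}.

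Passing each black vertex of a minimal cut on its left side shows that the height change is $\#\mathrm{left}$ plus a constant. There are $2\|v\|$ black vertices per period. So $\xi\cdot v$, for $\xi\in\Pi$, ranges within an interval of length $2\|v\|$. Since $\Pi\supset N'$, this interval is $[-\|v\|,\|v\|]$. This determines the constant and shows that $\Pi=N'$.
\end{proof}

\section{Gibbs measures for forests}

\subsection{Frozen rays}

Without a slope, Lemma \ref{winding} does not apply, and the winding could make $h$ steeper than $k$. We show that it cannot make $h$ maximally steep.

\begin{lemma}\label{notfrozen}
Consider a move-invariant measure on admissible forests that satisfies \eqref{NF} almost surely. Its image under $\tau$ is not frozen along a ray.
\end{lemma}

\begin{proof}
Suppose that it is, with normal $v$ and sequence $n$. Let $\kappa_0$ be the piece of the corresponding minimal cut that runs from near $0$ to near $nv$, and let $\ell$ be its number of vertices. By \eqref{cut}, the cut has a side, which we call the \emph{back}, to which an expected number $o(\ell)$ of the arrows on $\kappa_0$ point. Fix a long vector $y\in\Z^2$ pointing to the front, and put $\kappa_j=\kappa_0+jy$. Heights are Lipschitz. So for each fixed $j$, the number $m_j$ of primal and dual arrows on $\kappa_j$ that point to the back has expectation $o(\ell)$.

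Close off the region between $\kappa_j$ and $\kappa_{j+1}$ by two curves of bounded length passing through vertices and faces. From each vertex of $\kappa_j$, follow the arrows until reaching one of the other three sides or a vertex of $\kappa_j$ whose arrow points back. If these $\ell$ paths have $r$ distinct endpoints, then together with $\kappa_j$ they enclose $\ell-r$ regions. A dual path can leave such a region only through a face of $\kappa_j$ whose arrow points back. Hence $\ell-r\le m_j+C$.

Call a vertex of $\kappa_j$ \emph{clean} if its path ends on $\kappa_{j+1}$ and no other of the paths has the same endpoint. We have shown that all but $C(m_j+1)$ vertices are clean. Call a vertex \emph{absorbed} if it is clean, is not on a trunk, and its path ends on a trunk.

Let $u,u'$ be consecutive vertices of $\kappa_j$, and fix a simple path $\beta$ from $u$ to $u'$ along their common face. Suppose that $u\notin\gamma$. If $\beta$ meets a trunk, direct it from $u$ to its first trunk vertex. Otherwise, choose a vertex of $\beta$ whose forward path does not return to $\beta$, and direct the rest of $\beta$ toward it. In both cases we have made a move of bounded size. After it, either $u$ is absorbed or one of $u,u'$ is not clean. By move-invariance,
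\[
\Pr(u\notin\gamma)\le C\Pr(u\text{ is absorbed, or one of }u,u'\text{ is not clean}).
\]

Let $e_j$ be the expected number of vertices of $\kappa_j$ that are not on a trunk. Summing over $u$, the expected number of absorbed vertices is at least $ce_j-o(\ell)$. The clean trunk vertices and the absorbed vertices lead to distinct trunk vertices of $\kappa_{j+1}$. Therefore
\[
e_{j+1}\le(1-c)e_j+o(\ell).
\]
Starting from an arbitrarily negative $j$, we get $e_0=o(\ell)$.

So, with an exception of expected size $o(\ell)$, the vertices of $\kappa_1$ are reached by a trunk from the back and have arrows pointing to the front. The increment of $k$ along $\kappa_1$ therefore has absolute value $\ell-o(\ell)$ in probability. This contradicts \eqref{NF}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

The event that there is no trunk is preserved by Gibbs resampling, so we may treat it separately. On this event the measure is $\mu_{0,0}$. For $M\not\equiv0$ this follows from Lemma \ref{trunklaw}. For $M\equiv0$ it is \cite[Lemma 3.1]{Sh2}, whose proof uses no invariance and applies equally with conductances.

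Orient the trunks by a fair coin, and resample the other arrows from $\tilde P_\gamma$. If the result is not admissible, reverse all trunks. This event is invariant under moves, and reversal preserves ratios of weights. So we obtain a move-invariant measure on admissible forests, with the same unoriented trunks as $\mu$. Its image under $\tau$ is a dimer Gibbs measure.

Almost every extremal component of this image comes, by Lemma \ref{temperley}, from a move-invariant measure satisfying \eqref{NF}. By Lemma \ref{notfrozen} and Theorem \ref{dimers}, the component is $\nu_\xi$ for some $\xi$ in the interior of $\Pi=N'$.

For $\xi\ne0$, Lemma \ref{identify} says that $\nu_\xi$ has the trunks of $\mu_{s,t}$ with $J(s,t)=-\xi$. To identify $\nu_0$, apply the preceding paragraph to $\tilde P_\emptyset$ if $M\not\equiv0$, and to the spanning tree if $M\equiv0$. These measures are move-invariant and admissible, and they have no trunks. So their images can only be $\nu_0$, and $\nu_0$ has no trunks.

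Thus the law of the trunks under $\mu$ is a mixture of their laws under the $\mu_{s,t}$, with $(s,t)$ interior. By Lemma \ref{trunklaw}, the law of the trunks determines the measure. \hfill$\square$

\subsection{The boundary of the polygon}

\begin{proof}[Proof of Proposition \ref{boundary}]
On $\Z^2$ we have $N=\{|s|+|t|\le1\}$. Given a sequence $(a_i)_{i\in\Z}$ with values in $\{\text{right},\text{up}\}$, give the vertex $(x,y)$ the arrow $a_{x+y}$. The resulting forest $F$ consists of parallel monotone trunks that cover all vertices.

Consider another completion in a finite set $\Lambda$ with the same connections. It joins the endpoints of each piece of trunk in $\Lambda$ by disjoint paths, each with at least as many vertices as before. The old pieces already covered $\Lambda$. So the new paths are again monotone and cover $\Lambda$. The new arrows then define a bijection from each antidiagonal to the next, which forces all arrows on an antidiagonal to agree. Hence the completion is $F$.

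So every law on the sequences $(a_i)$ gives a Gibbs measure. If ``right'' has frequency $s$, the slope is $(s,t)$. Distinct stationary ergodic laws with this frequency give distinct invariant ergodic measures. A single sequence gives a measure that is not invariant.
\end{proof}

\section{Open question}

We have not removed the hypothesis that the trunks are parallel. It is used in Lemma \ref{temperley}: for other connection patterns, such as a three-pronged singularity or a tree with three ends, a finite change of dimers can alter the connections at infinity. Can such a configuration occur under a Gibbs measure whose trunks stay below maximal density at large scales?

\end{document}
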